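# The Ten Martini theorem for the Landau Hamiltonian with a typical periodic potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a typical smooth periodic potential in the plane, the whole spectrum of the magnetic Schrödinger operator is a Cantor set. This holds simultaneously for every irrational flux and every nonzero coupling constant. For a typical potential with a rotational symmetry of order 3, 4 or 6, the spectrum also has Lebesgue measure zero. No semiclassical or smallness assumption is made. We also remove the arithmetic condition from the Cantor spectrum theorems of Helffer–Sjöstrand and Helffer–Pankrashkin.

## 1. Introduction

Let $\Gamma\subset\mathbb R^2$ be a lattice with cell $Q$, and let $V$ be real, smooth and $\Gamma$-periodic. On $L^2(\mathbb R^2)$ consider
$$H=H(B,V)=\Pi_1^2+\Pi_2^2+V,\qquad \Pi=-i\nabla-\tfrac B2(-x_2,x_1).$$
The flux is $\theta=B|Q|/2\pi$. Since the work of Azbel and Hofstadter, the spectrum has been expected to be a Cantor set when $\theta$ is irrational. Here a *Cantor set* is a nonempty, closed, nowhere dense set without isolated points. It may be unbounded.

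### Previous results

For the almost Mathieu operator this is the Ten Martini theorem of Avila and Jitomirskaya [AJ]. At critical coupling the spectrum has measure zero, by Last [La] and Avila–Krikorian [AK]. Zero measure is also known for some other models that reduce exactly to Jacobi matrices [BHJ, BJK]. Ge, Jitomirskaya and You recently proved Cantor spectrum at all irrational frequencies for one-dimensional discrete Schrödinger operators with analytic potentials, at type I energies [GJY1] and at supercritical energies [GJY2].

Much less is known in the plane. Helffer and Sjöstrand [HS] proved that parts of the spectrum are Cantor sets of measure zero, for certain square-symmetric potentials in asymptotic regimes. Helffer and Pankrashkin [HP] did the same for point interactions. Both results require every partial quotient of the effective flux to be large, so they cover a null set of fluxes. Dinaburg, Sinai and Soshnikov [DSS] found spectrum of positive measure for small, strongly anisotropic potentials.

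To my knowledge, no potential was known for which the whole spectrum of $H(B,V)$ is a Cantor set, even at a single flux.

### New results

Let $n\in\{1,3,4,6\}$, and suppose that the rotation $\sigma$ by $2\pi/n$ preserves $\Gamma$. Let $\mathcal V_n$ be the Fréchet space of real, smooth, $\Gamma$-periodic, $\sigma$-invariant potentials. The case $n=1$ imposes no symmetry. Let $W_1,W_2,\dots$ be a basis of the trigonometric polynomials in $\mathcal V_n$.

Call a subset of $\mathcal V_n$ **negligible** if it is covered by countably many closed sets $Z$ with the following property: for some $k$, the set $Z$ meets every translate of $\operatorname{span}(W_1,\dots,W_k)$ in a Lebesgue null set.

A negligible set is meagre in $\mathcal V_n$. It is also meagre in any continuously embedded Banach space containing the $W_j$, such as a space of analytic potentials. By Fubini's theorem, it is almost surely avoided by $V_0+\sum\epsilon_j\omega_jW_j$. Here $V_0\in\mathcal V_n$ is arbitrary, the $\omega_j$ are independent and uniform in $[-1,1]$, and the $\epsilon_j>0$ decay fast enough for convergence.

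**Theorem A.** *There is a negligible set $\mathcal N\subset\mathcal V_n$ such that the following hold for every $V\in\mathcal V_n\setminus\mathcal N$, every real $\lambda\ne0$ and every $B$ with irrational flux.*

1. *The spectrum of $H(B,\lambda V)$ is a Cantor set.*
2. *If $n\in\{3,4,6\}$, it has Lebesgue measure zero.*

An exceptional set is necessary. Constant potentials give isolated Landau levels, and nonconstant potentials depending on one variable give intervals. Theorem A does not decide whether a given potential is exceptional.

Near Harper's operator there are no exceptions.

**Theorem B.** *Let $P(x,p;\mu)$ be $2\pi$-periodic in $x$ and $p$, real for real arguments, and invariant under $(x,p)\mapsto(-p,x)$. Suppose that for $|\mu|<4$ and $|\operatorname{Im}x|+|\operatorname{Im}p|<20$ it is holomorphic and*
$$|P-(\cos x+\cos p+\mu)|\le 1/20 .$$
*Let $\widehat P_h(\mu)$ be its Weyl $h$-quantization. For every irrational $h/2\pi$, the set $\{\mu\in(-4,4):0\in\operatorname{spec}\widehat P_h(\mu)\}$ is a Cantor set of measure zero.*

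This covers all "strong type I" symbols of [HS, HP] with $\varepsilon(P)<1/20$. For the point interaction Hamiltonian $H_{h,\alpha}$ of [HP], Theorem 6.4 and Lemma 6.3 there reduce the spectral problem to such a symbol by an analytic change of spectral parameter. This gives the following.

**Corollary.** *For each $E_0>0$ there are $\alpha_0,h_0>0$ such that $\operatorname{spec}H_{h,\alpha}\cap(-\infty,-E_0)$ is a Cantor set of measure zero whenever $0<\alpha<\alpha_0$, $0<h<h_0$ and $h/2\pi$ is irrational.*

### Method and notation

We use Faddeev's Green functions $G_y(E)$, the inverses of $H-E$ in the spaces with weight $e^{y\cdot x}$. Section 2 shows that at irrational flux such inverses exist for most small $y$, even when $E$ lies in the spectrum. This extends the basic theorem of Avila's global theory [Av, AJS] to arbitrary exponentially decaying hopping. For other approaches to infinite range, see [GJY2, LWYZ].

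Section 3 proves an identity of Kotani type: for almost every $E$, the sum $G_y+G_{-y}$ is the same for all these small $y$. Consequently, any failure of Theorem A forces a smooth equation on $(B,V)$. Sections 5–7 show that these equations have infinite codimension, so varying $B$ and $\lambda$ does not suffice to satisfy them.

The flux is irrational throughout, except in Lemma 4.1 and Section 5. Inner products are antilinear in the first slot, and $u\otimes\bar v$ denotes the kernel $u(x)\overline{v(x')}$. The magnetic translations, acting on functions on $\mathbb R^2$ or on $\Gamma$, are
$$T_\gamma u(x)=e^{iB\gamma\wedge x/2}u(x-\gamma),\qquad T_\gamma T_\beta=e^{iB\gamma\wedge\beta}T_\beta T_\gamma\qquad(\gamma,\beta\in\Gamma).$$
The characters $\gamma\mapsto e^{iB\gamma\wedge\beta}$ are dense in the dual torus. Hence
$$c\in\ell^1(\Gamma),\quad \sum_\gamma e^{iB\gamma\wedge\beta}c_\gamma=0\ \text{ for all }\beta\in\Gamma\quad\Longrightarrow\quad c=0.\tag{1.1}$$

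## 2. Determinants of weighted lattice operators

The operators on $\ell^2(\Gamma;\mathbb C^N)$ that commute with all $T_\gamma$ form a finite von Neumann algebra with faithful trace $\tau(L)=\operatorname{tr}L(0,0)$. For $r>0$, let $\mathcal A_r$ be the subalgebra on which
$$\|L\|_r=\sum_x\|L(x,0)\|e^{r|x|}<\infty.$$

Let $D(L)=\tau(\log|L|)\in[-\infty,\infty)$ be the logarithm of the Fuglede–Kadison determinant. It is upper semicontinuous and plurisubharmonic. At an invertible $L$ it is smooth, with differential $W\mapsto\operatorname{Re}\tau(L^{-1}W)$ [FK, Br].

For $L\in\mathcal A_r$ and $y\in\mathbb R^2$ with $|y|<r$, put
$$L_y=e^{y\cdot x}Le^{-y\cdot x},\qquad R(y)=D(L_y).$$
This is an analogue of the Ronkin function. An imaginary shift of $y$ is a trace-preserving unitary conjugation. So $R$ is either convex or identically $-\infty$.

If $L_y$ is invertible, define the matrix $M_y=e^{-y\cdot x}L_y^{-1}e^{y\cdot x}$. Its entries are holomorphic in $y$ and unchanged by imaginary shifts, so they are locally constant. Moreover,
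$$\nabla R(y)=\tau(L_y^{-1}[x,L_y])=\operatorname{tr}(M_y[x,L])(0,0)\in\Gamma.\tag{2.1}$$
The membership in $\Gamma$ is the standard integrality of the winding number. That number is additive and depends only on the class of $L_y$ in $K_1$ of the rotation algebra, which is generated by the two elementary hopping unitaries [Co, PV].

**Proposition 2.1.** *Suppose $R$ is finite. Then $L_y$ is invertible if and only if $R$ is differentiable at $y$. Locally, $R$ is the maximum of finitely many affine functions with gradients in $\Gamma$.*

*Proof.* It suffices to show that $R$ is not differentiable where $L_y$ is not invertible. Indeed, a convex function is the supremum of its tangent planes at points of differentiability, and (2.1) then allows locally only finitely many such planes.

Replace $L$ by $L_y$ and change coordinates. We may thus assume that $y=0$, that $\Gamma=\mathbb Z^2$, and that $L$ is not invertible.

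*Step 1: one solution.* In a finite von Neumann algebra, a noninvertible element is not bounded below. Use the Bloch decomposition for $T_{e_2}$. For each $\epsilon>0$ it gives an eigenfunction $v\neq0$ of $T_{e_2}$, with unimodular eigenvalue, such that $\|Lv\|\le\epsilon\|v\|<\infty$. These norms are taken on the row $x_2=0$.

Put $w_t(x)=(1+(x_1-t)^2)^{-1}$. Summing over $t\in\mathbb Z$ shows that some $t$ satisfies
$$\epsilon^{-2}\|w_tLv\|^2+\|w_tv\|^2\le C|v(t,0)|^2,$$
with $C$ an absolute constant. Translate $t$ to $0$, normalize, and take a pointwise limit along a sequence $\epsilon\to0$. We obtain an eigenfunction $u$ of $T_{e_2}$ with
$$Lu=0,\qquad |u(0)|=1,\qquad |u(x)|\le C(1+x_1^2).$$

*Step 2: many solutions.* Let $q$ be a continued fraction denominator of $\theta$, and put $u_j=T_{je_1}u$ for $0\le j<q$. The eigenphases of the $u_j$ under $T_{e_2}$ are $1/(2q)$-separated modulo $1$. For phases $\alpha_j$ with this separation, the Montgomery–Vaughan inequality [MV] gives
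$$\sum_{k=1}^{4q}\Big|\sum_ja_je^{2\pi ik\alpha_j}\Big|^2\ge 2q\sum_j|a_j|^2.$$
Apply it on each column, and use $|u_j(je_1)|=1$. This gives
$$\Big\|\sum_jc_ju_j\Big\|_{\ell^2([0,4q]^2)}\ge|c|\qquad(c\in\mathbb C^q).\tag{2.2}$$

*Step 3: a lower bound.* Fix a smooth function $\Phi$ with $-1\le\Phi\le0$, supported in $6\le|x|\le10$ and equal to $-1$ on $7\le|x|\le9$. For small $\delta>0$ put
$$\phi(x)=\delta q\,\Phi(x/q),\qquad L_\phi=e^\phi Le^{-\phi},\qquad\Lambda=\mathbb Z^2\cap\{|x|\le11q\}.$$
Let $A_\phi$ be the compression of $L_\phi^*L_\phi$ to $\Lambda$. These matrices are bounded uniformly in $q$. By the Cauchy–Binet formula,
$$\det A_\phi=\sum_S|\det L_{S,\Lambda}|^2\exp\Big(2\sum_{(x,i)\in S}\phi(x)-2N\sum_{x\in\Lambda}\phi(x)\Big),$$
where $S$ runs over sets of $N|\Lambda|$ rows. Since $\phi\le0$ and $\phi$ vanishes off $\Lambda$, each exponential is at least $1$. Jensen's inequality in an eigenbasis of $A_0$ now gives
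$$\log\det A_\phi\ge\log\det A_0\ge|\Lambda|\,\tau(\log L^*L)=2|\Lambda|R(0).\tag{2.3}$$

*Step 4: an upper bound.* Let $w=e^\phi1_{\{|x|\le8q\}}\sum c_ju_j$. By (2.2), $\|w\|\ge|c|$.

The function $L1_{\{|x|\le8q\}}\sum c_ju_j$ is bounded by $q^{C}|c|$ times a factor that decays exponentially with the distance from the circle $|x|=8q$. Within distance $q$ of that circle, $e^\phi=e^{-\delta q}$. Hence, for small $\delta$ and large $q$,
$$\|L_\phi w\|\le e^{-\delta q/2}\|w\|.$$
So $A_\phi$ has at least $q$ eigenvalues not exceeding $e^{-\delta q}$. For $\eta>0$ it follows that
$$\log\det A_\phi\le\operatorname{Tr}\log(A_\phi+\eta)-\delta q^2-q\log\eta.\tag{2.4}$$

For every continuous $g$, as $q\to\infty$,
$$q^{-2}\operatorname{Tr}g(A_\phi)\longrightarrow\int_{|x|\le11}\tau\big(g(|L_{\delta\nabla\Phi(x)}|^2)\big)\,dx.$$
For polynomials this follows from the exponential decay of $L$ and from
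$$\phi(x)-\phi(x')=\delta\nabla\Phi(x/q)\cdot(x-x')+O(|x-x'|^2/q).$$
The general case follows by uniform approximation.

Combine (2.3) and (2.4), let $q\to\infty$, and then let $\eta\downarrow0$. We obtain
$$\int\big(R(\delta\nabla\Phi(x))-R(0)\big)\,dx\ge\delta/2 .$$
Since $\int\nabla\Phi=0$, the left side would be $o(\delta)$ if $R$ were differentiable at $0$. ∎

When $R$ is finite, the weights $y$ for which $L_y$ is invertible therefore form open convex **cells** with dense union. The matrix $M_y$ is constant on each cell. Different cells have different gradients, and hence different matrices by (2.1).

The subdifferential $\mathcal P=\partial R(0)$ is a lattice polygon, and near $0$ we have $R(y)=R(0)+\max_{m\in\mathcal P}m\cdot y$. The polygon is a point exactly when $L$ is invertible.

Call $y$ **adjacent** if $L_{sy}$ is invertible for all $0<s\le1$. By convexity, this is equivalent to $L_y$ being invertible with $\nabla R(y)\in\mathcal P$.

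## 3. A reflectionless identity

A **monotone pencil** is a holomorphic map $z\mapsto L(z)\in\mathcal A_r$, defined on a disc centred on $\mathbb R$, such that for some $c>0$
$$L(\bar z)=L(z)^*,\qquad \operatorname{Im}L(z)\le-c\operatorname{Im}z\quad(\operatorname{Im}z>0).$$

**Proposition 3.1.** *For almost every real $E$ in the disc, the function $R$ of $L(E)$ is finite, and every adjacent $y$ satisfies, entrywise,*
$$L(E+i0)^{-1}+L(E-i0)^{-1}=M_y(E)+M_{-y}(E).$$

*Proof.* The function $D(L(z))$ is subharmonic and finite off the real axis. So it is finite at almost every real point.

Fix a finitely supported vector $a$ and put $W=\sum_\gamma T_\gamma a\otimes\overline{T_\gamma a}$. Then $W\ge0$ has finite range, and $\tau(WX)=\langle a,Xa\rangle$ for $X$ commuting with the $T_\gamma$. For real $t$ and $\operatorname{Im}z>0$ put
$$F_t(z)=\int_0^1\tau\big(W(L(z)+stW)^{-1}\big)\,ds.$$
Then $\operatorname{Im}F_t\ge0$, and $F_t(z)\to F_0(z)=\langle a,L(z)^{-1}a\rangle$ as $t\to0$. Also
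$$t\operatorname{Re}F_t(z)=D(L(z)+tW)-D(L(z)).$$

We first show that, for almost every $E$,
$$\liminf_{k}\operatorname{Re}F_{1/k}(E+i0)\le\operatorname{Re}F_0(E+i0)\le\limsup_k\operatorname{Re}F_{-1/k}(E+i0).\tag{3.1}$$
The argument is of a kind familiar from Kotani–Remling theory [Re]. Fix a rational $b$ and an integer $k_0$. Let $A$ be the set where $\operatorname{Re}F_{1/k}(E+i0)\ge b$ for all $k\ge k_0$.

The functions $\pi-\arg(F_{1/k}+i-b)$ are bounded, positive and harmonic on the upper half-disc. For $k\ge k_0$ their boundary values on $A$ are at least $\pi/2$. So they dominate $\pi/2$ times the harmonic measure of $A$, and so does their limit. Hence $\operatorname{Re}F_0(E+i0)\ge b$ almost everywhere on $A$. This proves the first inequality in (3.1), and the second is symmetric.

Now let $y$ be adjacent at $E$, with gradient $m$. For $(z,t)$ near $(E,0)$, the operator $(L(z)+tW)_y$ is invertible, and its gradient is still $m$ by (2.1). Convexity gives
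$$D(L(z)+tW)\ge D\big((L(z)+tW)_y\big)-m\cdot y.$$
Equality holds at $(E,0)$ because $y$ is adjacent. By upper semicontinuity, $\limsup_{z\to E}D(L(z))\le D(L(E))$. So whenever the boundary value exists,
$$t\operatorname{Re}F_t(E+i0)\ge D(L(E)_y+tW_y)-D(L(E)_y)=t\operatorname{Re}\langle a,M_y(E)a\rangle+O(t^2).$$
Take $t=\pm1/k$ and use (3.1). This gives $\operatorname{Re}F_0(E+i0)=\operatorname{Re}\langle a,M_y(E)a\rangle$. Since $M_y(E)^*=M_{-y}(E)$, polarization over countably many $a$ finishes the proof. ∎

### Proof of Theorem B

Take $\Gamma=\mathbb Z^2$, $N=1$ and $z=-2\mu$. Define $L(z)$ by letting $L(z)(m,0)$ be the $m$-th Fourier coefficient of $2P$. With $B=\pm h$, the operators $L(z)$ and $2\widehat P_h(\mu)$ represent the same element of the irrational rotation algebra. That algebra is simple, so they have the same spectrum.

Let $U_j$ be the hopping unitary with $U_j(x,0)=\delta_{x,e_j}$. By Cauchy's estimates,
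$$L(z)=U_1+U_1^*+U_2+U_2^*-z+S(z),\qquad\|S(z)\|_8\le\tfrac1{10}\sum_me^{8|m|-20\|m\|_\infty}<1$$
for $|z|<8$. On $|z|<6$ we have $\|S'\|\le1/2$, so $L$ is a monotone pencil there. It commutes with the quarter turn.

Let $\Sigma$ be the set of real $E$ at which $L(E)$ is not invertible. It is a closed subset of $[-5,5]$. It is nonempty because $L(E)$ passes from positive to negative as $E$ increases.

Let $E\in\Sigma$. At $y=\pm5e_j$ we have
$$L_y=e^5U_j^{\pm1}(1+X),\qquad\|X\|<9e^{-5}<0.1.$$
Hence $\nabla R(y)=\pm e_j$, and by convexity $R(0)\ge R(y)-5>-1$.

At $y=(\pm5,\pm5)$ we have $R(y)\le\log(2e^5+7)<6$. So every $m\in\mathcal P$ satisfies $|m_1|+|m_2|<7/5$. The lattice polygon $\mathcal P$ is not a point and is invariant under the quarter turn. It therefore contains $\pm e_1$ and $\pm e_2$, and all four weights $\pm5e_j$ are adjacent.

By the Neumann series, the entry $(M_y+M_{-y})(-e_1,0)$ is within $1/4$ of $1$ for $y=5e_1$. For $y=5e_2$ it is within $1/4$ of $0$. So the identity of Proposition 3.1 fails at every $E\in\Sigma$, and $|\Sigma|=0$.

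Finally, suppose $E$ is isolated in $\Sigma$, and put $\nu(E)=\tau(1_{(-\infty,0)}(L(E)))$. Then $\nu(E+t)-\nu(E-t)$ is independent of small $t>0$. Since $-3/2\le L'\le-1/2$, the min–max principle places this number between
$$\tau\big(1_{[-t/2,t/2)}(L(E))\big)>0\qquad\text{and}\qquad\tau\big(1_{[-2t,2t]}(L(E))\big).$$
Letting $t\to0$ shows that $L(E)$ has a kernel. This contradicts $R(0)>-1$. ∎

## 4. Green functions in the plane

Put $H_y=(\Pi+iy)^2+V$, on the domain of $H$. When $H_y-z$ is invertible, define
$$G_y(z)=e^{-y\cdot x}(H_y-z)^{-1}e^{y\cdot x}.$$
Write $G(z)$ for the usual resolvent, which is the case $y=0$. The operator $G_y(z)$ commutes with the $T_\gamma$, is locally constant in $y$, and satisfies $G_y(z)^*=G_{-y}(\bar z)$. Call $y$ adjacent at $E$ if $H_{sy}-E$ is invertible for $0<s\le1$.

We record some standard facts.

**Lemma 4.1.** *Invertibility of $H_y-z$ is an open condition on $(B,V,y,z)$. The inverse preserves the Schwartz space and acts on it smoothly in $(B,V)$. Locally in the parameters, all resulting seminorm bounds are polynomial in $\|(H_y-z)^{-1}\|$.*

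*Proof.* Openness in $(V,y,z)$ follows from a Neumann series. To pass from $B$ to $B'$, use a quadratic partition of unity at scale $|B-B'|^{-1/2}$, and gauge away the constant part of the change in vector potential on each piece. The commutators and the remaining perturbations are $O(|B-B'|^{1/2})$ relative to the graph norm. So lower bounds for $H_y-z$ and its adjoint persist.

The other assertions follow by commuting $x$ and $\Pi$ through the inverse, and from the resolvent identity. ∎

**Reduction to a pencil.** Fix $E_*\in\mathbb R$. For linearly independent $\varphi_1,\dots,\varphi_N\in C_c^\infty(Q)$, with $Q$ the open cell, define
$$J:\ell^2(\Gamma;\mathbb C^N)\to L^2(\mathbb R^2),\qquad J(\delta_\gamma\otimes e_i)=T_\gamma\varphi_i.$$
This map intertwines the magnetic translations.

We can choose the $\varphi_i$ so that $H'=H+JJ^*\ge E_*+2$. Indeed, by Neumann bracketing it suffices to take $L^2$-approximations to large multiples of the low Neumann eigenfunctions on $Q$. Adding further functions preserves the inequality.

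For $|z-E_*|<1$ put
$$L(z)=1-J^*(H'-z)^{-1}J.$$
The Combes–Thomas estimate gives $L(z)\in\mathcal A_r$ for some $r>0$. The operator $(H'-z)^{-1}J$ is bounded below, because $J$ is bounded below and $H'J$ is bounded. Hence $L$ is a monotone pencil.

If $r$ is small and $|y|<r$, the resolvent identity shows that $L(z)_y$ is invertible exactly when $H_y-z$ is. In that case
$$M_y(z)=1+J^*G_y(z)J.\tag{4.1}$$

Let $\mathcal D$ be the space of test functions that vanish near the boundaries of the cells $Q+\gamma$. Given $a,b\in\mathcal D$, we can choose $J$ with $a,b$ in its range. Proposition 3.1 then gives, for almost every $E$ and every adjacent $y$,
$$\langle a,(G(E+i0)+G(E-i0))b\rangle=\langle a,(G_y(E)+G_{-y}(E))b\rangle.\tag{4.2}$$
By density, for almost every $E$ the operator $G_y(E)+G_{-y}(E)$ is the same for all adjacent $y$.

## 5. Relations between Green functions are exceptional

For each open interval $I$ with rational endpoints, fix a nonzero $\varphi_I\in C_c^\infty(I)$. Let $y,y'\in\mathbb Q^2$, let $\mathcal C$ be a circle with rational centre and radius, and let $E\in\mathbb R$. For $k\ge0$ consider
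$$\oint_{\mathcal C}z^k(z-E)G(z)\,dz,\tag{a}$$
$$\int t^k\varphi_I(t)\big[G(t+i0)+G(t-i0)-G_y(t)-G_{-y}(t)\big]\,dt,\tag{b}$$
$$\int t^k\varphi_I(t)\big[G_y(t)+G_{-y}(t)-G_{y'}(t)-G_{-y'}(t)\big]\,dt.\tag{c}$$
The boundary values in (b) are distributional. By the Helffer–Sjöstrand formula, they contribute
$$2i\int z^k\operatorname{sgn}(\operatorname{Im}z)\,\bar\partial\tilde\varphi_I(z)\,G(z)\,d^2z,$$
where $\tilde\varphi_I$ is a fixed compactly supported almost analytic extension.

Each expression thus has the form $\int z^kG_y(z)\,d\mu(z,y)$, where $\mu$ is a compactly supported complex measure with $\int z^kd\mu=0$ for all $k$. Apart from the parameter $E$ in (a), there are countably many such $\mu$. By Lemma 4.1, each expression is defined on an open set of $(B,V)$, and its matrix elements between test functions are smooth there.

Call $\mu$ a **relation** at $(B,V)$ if its expression is defined and vanishes for all $k$.

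Let $\mathcal G=\{T_\gamma\sigma^l:\gamma\in\Gamma,\ 0\le l<n\}$. For $a,b\in C_c^\infty$, write $u=G_y(z)b$ and $v=G_y(z)^*a$, and put
$$K_{k,a,b}=\int z^k\sum_{g\in\mathcal G}gu\otimes\overline{gv}\;d\mu.\tag{5.1}$$
The functions $e^{y\cdot x}u$ and $e^{-y\cdot x}v$ are Schwartz. So (5.1) converges absolutely to a smooth kernel that commutes with $\mathcal G$. Let $\mathcal K_\mu$ be the span of these kernels.

We have $(H-z)u=b$ and $(H-\bar z)v=a$. If $\mu$ is a relation, it follows that
$$HK_{k,a,b}=K_{k,a,b}H=K_{k+1,a,b}.\tag{5.2}$$

**Proposition 5.1.** *Let $\mathcal N$ be the set of $V\in\mathcal V_n$ for which there are $B\ne0$, $\lambda\ne0$ and a relation $\mu$ at $(B,\lambda V)$ with $\dim\mathcal K_\mu=\infty$. Then $\mathcal N$ is negligible.*

The proof uses the density and the stress of a kernel:
$$\rho(K)(x)=K(x,x),\qquad S_\omega(K)=\rho\big((\omega\cdot\Pi)K(\omega\cdot\Pi)\big)\quad(\omega\in\mathbb R^2).$$
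Both are periodic functions. Direct differentiation gives
$$\rho(K\Pi_j)=\rho(\Pi_jK)+i\partial_j\rho(K).\tag{5.3}$$
Applying this to $\rho(HK-KH)=0$ shows that, for $K\in\mathcal K_\mu$,
$$\rho(K)=0\quad\Longrightarrow\quad\operatorname{div}\rho(\Pi K)=0.\tag{5.4}$$

**Lemma 5.2.** *Let $B\ne0$, let $\mu$ be a relation, and let $\mathcal K\subset\mathcal K_\mu$ be an $H$-invariant subspace. Put $\mathcal K_0=\{K\in\mathcal K:\rho(K)=0\}$. If $S_\omega(K)=0$ for all $K\in\mathcal K_0$ and all $\omega$, then $\mathcal K_0=0$.*

*Proof.* For $K\in\mathcal K_0$, (5.3) and (5.4) give $\rho(HK)=S_{e_1}(K)+S_{e_2}(K)=0$. So $\mathcal K_0$ is $H$-invariant.

Put $\Pi_\pm=\Pi_1\pm i\Pi_2$ and $\partial_\pm=-i(\partial_1\pm i\partial_2)$. Then $[\Pi_+,\Pi_-]=2B$ and $H=\Pi_-\Pi_++B+V$. A *moment of order $k$* is a function $\rho(XK)$, where $X$ is a product of $k$ factors $\Pi_\pm$. We show that all moments vanish on $\mathcal K_0$.

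Write $m_k=\rho(\Pi_+^kK)$. Expanding $\rho(\Pi_+^k(HK-KH))=0$ with (5.3) gives
$$2kB\,m_k+\partial_-m_{k+1}+\partial_+\rho(\Pi_-\Pi_+^kK)-\partial_+\partial_-m_k+\rho([\Pi_+^k,V]K)=0.\tag{5.5}$$
The same identity holds with $+$ and $-$ exchanged and $B$ replaced by $-B$. So every conclusion about $m_k$ also applies to $\rho(\Pi_-^kK)$.

The quadratic form $S_\omega(K)$ also vanishes at $\omega=(1,i)$. This says that $m_2=\partial_+m_1$. Then (5.5) with $k=1$ reduces to $2Bm_1=0$. Thus the moments of order at most $1$ vanish.

Suppose that all moments of order less than $k$ vanish on $\mathcal K_0$, where $k\ge2$. A moment of order $k$ containing both $\Pi_+$ and $\Pi_-$ is a combination of lower moments of $K$ and $HK$, so it vanishes. Now (5.5) with index $k-1$ gives $\partial_-m_k=0$. Since $m_k$ is periodic, it is constant. Integrating (5.5) with index $k$ over $Q$ gives $2kB\int_Qm_k=0$. This completes the induction.

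Fix $K\in\mathcal K_0$ and $x'\in\mathbb R^2$. By (5.2) and the compact support of $\mu$, the series
$$w(x,s)=\sum_{k\ge0}\frac{s^{2k}}{(2k)!}(H^kK)(x,x')$$
converges in $C^\infty(\mathbb R^3)$. It solves the elliptic equation $(H-\partial_s^2)w=0$ and vanishes to infinite order at $(x',0)$. Aronszajn's strong unique continuation theorem [Ar] gives $w=0$. Hence $K=0$. ∎

*Proof of Proposition 5.1.* Let $i$ enumerate the triples $(k,a,b)$ with $a,b$ in a fixed countable dense subset of $C_c^\infty$. Write $K_i=K_{k,a,b}$ and
$$f_i(B,E,V)=\int z^k\langle a,G_y(z)b\rangle\,d\mu.$$
Consider a point at which $B\neq0$, $\mu$ is a relation, and $\dim\mathcal K_\mu=\infty$. All the $f_i$ vanish there. The span $\mathcal K$ of the $K_i$ is $H$-invariant, and it is infinite-dimensional by density. For $W\in\mathcal V_n$,
$$\partial_Wf_i=-\int z^k\langle v,Wu\rangle\,d\mu=-\frac1n\int_QW\rho(K_i).$$

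*Case 1: $\rho$ has infinite rank on $\mathcal K$.* Then the $V$-differentials of the $f_i$ span an infinite-dimensional space.

*Case 2: $\rho$ has finite rank on $\mathcal K$.* Then $\mathcal K_0\ne0$. By Lemma 5.2 there is a finite sum $K=\sum c_iK_i$ with $\rho(K)=0$ and nonzero stress. The function $f=\sum c_if_i$ has $\partial_Wf=0$ for all $W$ at our point. We show that its Hessian in $V$ has infinite rank.

Let $\Gamma^*=\{\xi:\xi\cdot\Gamma\subset2\pi\mathbb Z\}$. Choose $\eta\in\Gamma^*$ and $\xi_0\in\Gamma^*\setminus\{0\}$ such that, with $\omega=\xi_0/|\xi_0|$,
$$s_0:=\int_Qe^{i\eta\cdot x}S_\omega(K)\ne0.$$
Fix an integer $d$. For $1\le j\le d$ and a large integer $\ell$, put
$$\xi_j=j\ell\xi_0+\eta/2,\qquad Z_j^\pm=\sum_{l=0}^{n-1}\exp\big(i\,\sigma^l(\pm\xi_j+\eta/2)\cdot x\big).$$
These are invariant trigonometric polynomials. Extend the Hessian complex-bilinearly. By the resolvent identity,
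$$\partial_Z\partial_{Z'}f_i=\int z^k\langle v,(ZG_yZ'+Z'G_yZ)u\rangle\,d\mu .$$

We have $e^{-i\xi\cdot x}He^{i\xi\cdot x}=|\xi|^2+2\xi\cdot\Pi+H$. On functions $w$ with $e^{y\cdot x}w$ Schwartz, a finite Neumann expansion gives
$$e^{-i\xi\cdot x}G_y(z)e^{i\xi\cdot x}=\frac1{|\xi|^2}-\frac{2\xi\cdot\Pi+H-z}{|\xi|^4}+\frac{4(\xi\cdot\Pi)^2}{|\xi|^6}+O(|\xi|^{-5}).$$
The remainder is measured in the weighted $L^2$ norm, and its bound is $\mu$-integrable by Lemma 4.1.

Insert this expansion in $\partial_{Z_j^+}\partial_{Z_{j'}^-}f$. Terms with $j\ne j'$, or with different rotations $l\neq l'$, contain an oscillation of frequency comparable to $\ell$. They are therefore $O(\ell^{-5})$.

In the remaining terms, the parts odd in $\xi_j$ cancel. With $e_\eta=e^{i\eta\cdot x/2}$, these terms add up to
$$\int_Q\rho\Big(e_\eta\Big[\frac2{|\xi_j|^2}-\frac{2(H-z)}{|\xi_j|^4}+\frac{8(\omega\cdot\Pi)^2}{|\xi_j|^4}\Big]e_\eta K\Big)+O(\ell^{-5}),$$
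where $zK$ stands for $HK$, as in (5.2). We evaluate the three terms using $\Pi e_\eta=e_\eta(\Pi+\eta/2)$.

- The first vanishes because $\rho(K)=0$.
- The second is a multiple of $\int_Qe^{i\eta\cdot x}\,\eta\cdot\rho(\Pi K)$, which vanishes by (5.4).
- The third equals $8s_0|\xi_j|^{-4}$, by (5.3) and an integration by parts.

So the $d\times d$ matrix $\ell^4\partial_{Z_j^+}\partial_{Z_{j'}^-}f$ tends to an invertible diagonal matrix. As $d$ is arbitrary, the Hessian has infinite rank.

*Counting parameters.* In Case 1, take $p=(B,E,\lambda)$ and the equations $f_i(B,E,\lambda V)=0$. In Case 2, take $p=(B,E,\lambda,c)$, where $c$ is the finite list of coefficients, and the equations $(\partial_{W_j}f)(B,E,\lambda V)=0$.

In either case we can select real or imaginary parts of $1+\dim_{\mathbb R}p$ equations whose differentials along $W_1,\dots,W_k$ are independent, for some $k$. Only countably many systems $F(p,V)=0$ arise in this way.

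Fix one system and one $k$, and consider the solutions $(p,V)$ at which this rank condition holds. They form a locally closed set. This is a countable union of closed sets bounded in $p$, and the projections of those sets to $\mathcal V_n$ are closed.

When $V$ ranges over a translate of $\operatorname{span}(W_1,\dots,W_k)$, these solutions form a manifold of dimension $k-1$, by the implicit function theorem. Its projection to the translate is Lebesgue null. Hence $\mathcal N$ is negligible. ∎

To prove Theorem A, it remains to produce a relation with $\dim\mathcal K_\mu=\infty$ in three situations:

- the spectrum has an isolated point (Proposition 6.1);
- $n=1$ and the spectrum contains an interval (Proposition 6.2);
- $n\ge3$ and the spectrum has positive measure (Proposition 7.1).

We will use the following observation. If $\dim\mathcal K_\mu<\infty$, then some nonzero polynomial $p$ satisfies $p(H)\mathcal K_\mu=0$. By (5.2),
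$$\int z^kp(z)\sum_{g\in\mathcal G}gu\otimes\overline{gv}\;d\mu=0\qquad\text{for all }k,a,b.\tag{5.6}$$

## 6. Isolated points and intervals

**Proposition 6.1.** *If $\operatorname{spec}H$ has an isolated point $E$, there is a relation of type (a) with $\dim\mathcal K_\mu=\infty$.*

*Proof.* Let $P$ be the eigenprojection at $E$. Near $E$, the resolvent is $P/(E-z)$ plus a holomorphic function. So a small circle around $E$ gives a relation, and
$$K_{0,a,b}=2\pi i\sum_ggPb\otimes\overline{gPa}.$$
Choose $a$ such that $\psi=Pa\ne0$. The function $\psi$ is Schwartz. The space $\mathcal K_\mu$ contains the kernels
$$K_\beta=\sum_ggT_\beta\psi\otimes\overline{g\psi}\qquad(\beta\in\Gamma).$$
They define bounded operators by Schur's test, and they tend to $0$ pointwise as $\beta\to\infty$. On the other hand,
$$\langle T_\beta\psi,K_\beta\psi\rangle=\sum_g\langle T_\beta\psi,gT_\beta\psi\rangle\langle g\psi,\psi\rangle=\sum_\gamma e^{iB\gamma\wedge\beta}|\langle\psi,T_\gamma\psi\rangle|^2+o(1),$$
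because the terms with a nontrivial rotation tend to $0$.

Let $\beta\to\infty$ along a sequence for which $e^{iB\gamma\wedge\beta}\to1$ for every $\gamma$. Then $\|K_\beta\|\not\to0$. In a finite-dimensional space of kernels, pointwise convergence would imply norm convergence. So the $K_\beta$ span an infinite-dimensional space. ∎

**Proposition 6.2.** *Let $n=1$. If $\operatorname{spec}H$ contains an interval, there is a relation of type (b) with $\dim\mathcal K_\mu=\infty$.*

*Proof.* Take a pencil $L$ as in Section 4, and an open interval of spectrum inside its disc. Among the energies in this interval at which $R$ is finite, choose $E_0$ such that $\mathcal P(E_0)$ contains the fewest lattice points.

As $E\to E_0$, the convex function $R$ of $L(E)$ converges to that of $L(E_0)$ on the cells of $L(E_0)$. So it converges locally uniformly. Subdifferentials are upper semicontinuous and are lattice polygons, so $\mathcal P(E)\subset\mathcal P(E_0)$ for $E$ near $E_0$. By minimality these polygons are equal.

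Since $E_0$ is in the spectrum, $\mathcal P(E_0)$ has a vertex $m\ne0$. Take a rational $y$ in the corresponding cell. Then $y$ is adjacent at every point of a small rational interval $I$ around $E_0$. We may assume that $L(z)_{\pm y}$ is invertible on the closed disc with diameter $I$.

For $a,b\in\mathcal D$ put $g(z)=\langle a,G(z)b\rangle$ and $g_\pm(z)=\langle a,G_{\pm y}(z)b\rangle$. When $a=b$ and $C$ is large, the function
$$F=g-\tfrac12(g_++g_-)+iC$$
has $\operatorname{Im}F\ge1$ on the upper half-disc. By (4.2), the bounded harmonic function $\arg F$ has boundary value $\pi/2$ almost everywhere on $I$. By Schwarz reflection, $\log F$ continues analytically across $I$, and hence so does $g$.

The same holds from the lower half-plane, and for general $a,b\in\mathcal D$ by polarization. Thus
$$g(t+i0)+g(t-i0)=g_+(t)+g_-(t)\tag{6.1}$$
on $I$, both pointwise and as distributions. So (b) is a relation.

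Suppose that (5.6) holds. Replace $b$ by $T_\beta b$ and apply (1.1). The term $\gamma=0$ then vanishes by itself:
$$\int z^kp(z)\,u\otimes\bar v\,d\mu=0\qquad\text{for all }k.$$
Pair this kernel with $a$ and $b$. On the set where $p\varphi_I\ne0$ we get
$$g(t+i0)^2+g(t-i0)^2=g_+(t)^2+g_-(t)^2.$$
Together with (6.1) and analytic continuation, this gives $(g-g_+)(g-g_-)=0$ on the upper half-disc.

Fix $z$ in that half-disc. A product of two sesquilinear forms in $(a,b)$ vanishes identically, so one of them does. Thus $G(z)$ equals $G_y(z)$ or $G_{-y}(z)$. By (4.1) and (2.1), the winding number of $L(z)$ is then $\pm m\ne0$.

But $\operatorname{Im}L(z)$ is strictly negative, so $L(z)$ is homotopic to $-i$ through invertible elements. Its winding number is therefore $0$, a contradiction. ∎

## 7. Positive measure and crossing waves

**Proposition 7.1.** *Let $n\ge3$. If $\operatorname{spec}H$ has positive measure, there is a relation of type (c) with $\dim\mathcal K_\mu=\infty$.*

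*Proof.*

**Step 1: the relation.** For almost every $E$ in the spectrum, Proposition 2.1 applies to the pencil of Section 4, and (4.2) holds. The small weights $y$ at which $H_y-E$ is not invertible then form a nonempty finite union of rays. Each ray is orthogonal to a lattice vector.

This set is invariant under $y\mapsto-y$ and under $\sigma$. Since $n\ge3$, it consists of $s\ge2$ lines through the origin.

Let $\nu_j$, for $j\in\mathbb Z/2s$, be the unit vectors along the rays in counterclockwise order. Choose a rational adjacent weight $y_j$ between $\nu_j$ and $\nu_{j+1}$, with $y_{j+s}=-y_j$. Uncountably many energies share the same list $(y_j)$. Let $E_0$ be one of them that is an accumulation point of the others.

Write $G^j=G_{y_j}(z)$. By (4.2) and the identity theorem,
$$G^j+G^{j+s}\text{ is independent of }j,\text{ for all complex }z\text{ near }E_0.\tag{7.1}$$
So (c), with $y=y_0$, $y'=y_1$ and $I$ near $E_0$, is a relation.

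Put
$$\Delta_j=G^j-G^{j-1},\qquad\Delta'=\Delta_2+\dots+\Delta_s=G^s-G^1.$$
By (7.1), $\Delta_{j+s}=-\Delta_j$, and hence $\Delta_j(z)^*=-\Delta_j(\bar z)$. Different sectors have different gradients, so (2.1) and (4.1) show that $\Delta_1\ne0$ and $\Delta'\ne0$.

Suppose that $\dim\mathcal K_\mu<\infty$. We have
$$G^1=G^0+\Delta_1,\qquad G^s=G^0+\Delta_1+\Delta',\qquad G^{s+1}=G^0+\Delta'.$$
Therefore (5.6) and analytic continuation give, for all $z$ near $E_0$ and all test functions $a,b$,
$$\sum_{g\in\mathcal G}\Big(g\Delta_1b\otimes\overline{g\Delta'^*a}+g\Delta'b\otimes\overline{g\Delta_1^*a}\Big)=0.\tag{7.2}$$
We will contradict (7.2) at a nonreal $z$.

**Step 2: guided waves.** The kernel of $\Delta_j$ solves the homogeneous equation in both variables. Compute $\Delta_j$ using weights on either side of the ray $\nu_j$, and then, by (7.1), using weights on either side of the opposite ray. Elliptic regularity turns the weighted operator bounds into
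$$\Delta_j(x,x')=O\big(e^{-c|\nu_j\cdot(x-x')|+\varepsilon|x-x'|}\big).\tag{7.3}$$
Here $c>0$ is fixed, $\varepsilon>0$ is arbitrary, and $z$ is close enough to $E_0$, depending on $\varepsilon$.

Below, constants $c,C$ in exponents are independent of $\varepsilon$ and change only finitely many times. We take $\varepsilon$ small, and then take $z$ nonreal and close to $E_0$.

A *wave of type $j$* is a solution of $(H-z)w=0$ with $w=O(e^{-c|\nu_j\cdot x|+C\varepsilon|x|})$. Types are counted modulo $s$. Covariant derivatives obey the same bound. The product of two waves of different types decays exponentially in all directions.

Let $\omega$ be $\nu_1$ rotated by $\pi/2$. Choose a basis $\gamma_1,\gamma_2$ of $\Gamma$ with $\gamma_1$ a positive multiple of $\omega$. Write $x=t_1\gamma_1+t_2\gamma_2$, and put $Q_1=\{0<t_1,t_2<1\}$. Let $\chi=\chi(t_1)$ be smooth, equal to $0$ for $t_1\le0$ and to $1$ for $t_1\ge1$.

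If $w$ is of type 1, then
$$b=[\chi,H]w=(H-z)(1-\chi)w=-(H-z)\chi w$$
is $O(e^{-c|x|})$. Use the weights $c'\nu_1\pm C'\varepsilon\omega$, with $c'$ small and $C'$ large. They give $G^1b=(1-\chi)w$ and $G^0b=-\chi w$. For $2\le j\le s$, the bound (7.3) allows integration by parts in $\Delta_j(H-z)\chi w$. Hence
$$\Delta_1[\chi,H]w=w,\qquad\Delta'[\chi,H]w=0.\tag{7.4}$$

**Step 3: one-way waves.** We claim that, for compactly supported $b$, we can write $\Delta_1b=w^++w^-$, where $w^\pm$ is of type 1 and decays exponentially on the half-plane $\pm t_1>0$.

For $|\operatorname{Im}\zeta|<c$ put
$$\widehat\Delta(\zeta)=\sum_{k\in\mathbb Z}e^{-ik\zeta}T_{\gamma_2}^k\Delta_1.$$
Let $\mathcal E(\zeta)$ be its range on compactly supported $L^2$ functions. Every $u\in\mathcal E(\zeta)$ satisfies $(H-z)u=0$ and $T_{\gamma_2}u=e^{i\zeta}u$. Applying (7.4) term by term gives
$$u=\widehat\Delta(\zeta)1_{Q_1}[\chi,H]u.$$
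So $u$ is determined by its restriction to $Q_1$, and $\widehat\Delta(\zeta)1_{Q_1}[\chi,H]$ is a compact idempotent on $H^1(Q_1)$ with range $\mathcal E(\zeta)$. This idempotent is holomorphic in $(\zeta,z)$. Its finite rank $d$ is therefore independent of $\zeta$, $z$ and $\varepsilon$.

The spaces $\mathcal E(\zeta)$ form a holomorphic vector bundle over an annulus, and such a bundle is trivial. The translation $T_{\gamma_1}^{-1}$ acts on it as an analytic $GL(d,\mathbb C)$ cocycle over $\zeta\mapsto\zeta\pm2\pi\theta$. By (7.3), its Lyapunov exponents are $O(\varepsilon)$ throughout the strip.

We use two results of Avila, Jitomirskaya and Sadel [AJS, Theorems 1.2 and 1.4, and §3].

- The sum of the top $k$ exponents is convex in $\operatorname{Im}\zeta$, with slopes in $\frac1{d!}\mathbb Z$.
- Where this sum is affine and the $k$-th exponent exceeds the next one, the cocycle has a dominated splitting at index $k$. The splitting is holomorphic in $\zeta$.

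For small $\varepsilon$, the first result forces all exponents to be constant on $|\operatorname{Im}\zeta|<c/2$.

None of them is zero. Otherwise Oseledets' theorem at real $\zeta$ would give a nonzero solution of $(H-z)u=0$ with subexponential growth. The Combes–Thomas estimate excludes this for nonreal $z$.

The second result now gives a holomorphic invariant splitting $\mathcal E=\mathcal E^+\oplus\mathcal E^-$, with projections $\pi^\pm$. Elements of $\mathcal E^\pm$ decay exponentially as $t_1\to\pm\infty$. By unique ergodicity, this decay is uniform for real $\zeta$. Set
$$w^\pm=\frac1{2\pi}\int_0^{2\pi}\pi^\pm(\zeta)\widehat\Delta(\zeta)b\,d\zeta.$$
These functions add up to $\Delta_1b$. Shifting the contour shows that they are of type 1. Interpolating that bound with the uniform decay in $t_1$ proves the claim.

**Step 4: the contradiction.** For a type 1 wave $w^*$ at energy $\bar z$ and any wave $w$ at energy $z$, define the Wronskian
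$$\mathcal W(w^*,w)=\langle[\chi,H]w^*,w\rangle.$$
Integration by parts gives three properties.

1. It is unchanged when $\chi$ is translated. So $\mathcal W(T_\beta w^*,T_\beta w)=\mathcal W(w^*,w)$.
2. It vanishes if $w$ is of type $j\ne1$.
3. It vanishes if $w$ is of type 1 and both waves decay exponentially on the same half-plane $\pm t_1>0$.

By (7.4) at $\bar z$, we have $\mathcal W(w^*,\Delta_1b)=-\langle w^*,b\rangle$. This is nonzero for a suitable test function $b$ and a suitable $w^*$ in the range of $\Delta_1(\bar z)$ on test functions. Split both waves as in Step 3. By property 3, we obtain type 1 waves $w^*$ and $w$ that decay on *opposite* half-planes and satisfy $\mathcal W(w^*,w)\ne0$.

For these waves, $\mathcal W(T_\beta w^*,gT_\beta w)=0$ whenever $g\in\mathcal G$ contains a nontrivial rotation. Indeed, a half turn exchanges the two half-planes, so property 3 applies. Any other nontrivial rotation changes the type, so property 2 applies.

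Each term of (7.2) is a sum of products of waves of different types. So the series converges absolutely, with bound $O(e^{C\varepsilon(|x|+|x'|)})$, whenever $b=O(e^{-c|x|})$. By approximation, (7.2) holds for such $b$.

Take $b=[\chi,H]T_\beta w$, and pair (7.2) in the first variable with $[\chi,H]T_\beta w^*$. By (7.4) and the preceding remarks, only translations contribute:
$$\sum_{\gamma\in\Gamma}e^{iB\gamma\wedge\beta}\,\mathcal W(w^*,T_\gamma w)\,\overline{(T_\gamma\Delta'^*a)(x')}=0\qquad\text{for all }\beta\in\Gamma.$$
By (1.1), the term $\gamma=0$ vanishes. Since $\mathcal W(w^*,w)\ne0$, we get $\Delta'^*a=0$ for every test function $a$. This contradicts $\Delta'\ne0$. ∎

**Proof of Theorem A.** Let $\mathcal N$ be the negligible set of Proposition 5.1. Let $V\in\mathcal V_n\setminus\mathcal N$, let $\lambda\ne0$, and let the flux be irrational. By Proposition 6.1, the spectrum of $H(B,\lambda V)$ has no isolated point. If $n=1$, it contains no interval by Proposition 6.2. If $n\ge3$, it has measure zero by Proposition 7.1, and so again contains no interval. ∎

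## References

- [Ar] N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, *J. Math. Pures Appl.* 36 (1957).
- [Av] A. Avila, Global theory of one-frequency Schrödinger operators, *Acta Math.* 215 (2015).
- [AJ] A. Avila, S. Jitomirskaya, The Ten Martini Problem, *Ann. of Math.* 170 (2009).
- [AJS] A. Avila, S. Jitomirskaya, C. Sadel, Complex one-frequency cocycles, *J. Eur. Math. Soc.* 16 (2014).
- [AK] A. Avila, R. Krikorian, Reducibility or nonuniform hyperbolicity for quasiperiodic Schrödinger cocycles, *Ann. of Math.* 164 (2006).
- [BHJ] S. Becker, R. Han, S. Jitomirskaya, Cantor spectrum of graphene in magnetic fields, *Invent. Math.* 218 (2019).
- [BJK] S. Becker, S. Jitomirskaya, I. Krasovsky, Hidden singularity and fractal dimensions for extended Harper operators, arXiv:2610.35822.
- [Br] L. G. Brown, Lidskii's theorem in the type II case, in *Geometric Methods in Operator Algebras (Kyoto, 1983)*, Longman, 1986.
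- [Co] A. Connes, C\*-algèbres et géométrie différentielle, *C. R. Acad. Sci. Paris* 290 (1980).
- [DSS] E. Dinaburg, Ya. Sinai, A. Soshnikov, Splitting of the low Landau levels into a set of positive Lebesgue measure under small periodic perturbations, *Comm. Math. Phys.* 189 (1997).
- [FK] B. Fuglede, R. Kadison, Determinant theory in finite factors, *Ann. of Math.* 55 (1952).
- [GJY1] L. Ge, S. Jitomirskaya, J. You, The Robust Ten Martini Problem, arXiv:2609.15812.
- [GJY2] L. Ge, S. Jitomirskaya, J. You, The Supercritical Ten Martini Problem, arXiv:2611.13068.
- [HP] B. Helffer, K. Pankrashkin, Semiclassical reduction for magnetic Schrödinger operator with periodic zero-range potentials and applications, arXiv:0802.1414.
- [HS] B. Helffer, J. Sjöstrand, Semi-classical analysis for Harper's equation I–III, *Mém. Soc. Math. France* 34 (1988), 40 (1990), 39 (1989).
- [La] Y. Last, Zero measure spectrum for the almost Mathieu operator, *Comm. Math. Phys.* 164 (1994).
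- [LWYZ] X. Li, Z. Wang, J. You, Q. Zhou, Transfer operators, canonical center dynamics, and spectral applications for long-range operators, arXiv:2606.29154.
- [MV] H. Montgomery, R. Vaughan, Hilbert's inequality, *J. London Math. Soc.* 8 (1974).
- [PV] M. Pimsner, D. Voiculescu, Exact sequences for K-groups and Ext-groups of certain cross-product C\*-algebras, *J. Operator Theory* 4 (1980).
- [Re] C. Remling, The absolutely continuous spectrum of Jacobi matrices, *Ann. of Math.* 174 (2011).
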